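\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{comments}[theorem]{Examples and comments}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}[1]{\C\mathrm{P}^{#1}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bS}{\mathbf{S}}

\title{Knotted Lagrangian spheres without integer gradings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

A smooth isotopy class of spheres in a symplectic manifold $(M^{2n},\omega)$ can contain infinitely many Lagrangian isotopy classes. One then says that $M$ contains infinitely many symplectically knotted Lagrangian spheres. Seidel discovered this phenomenon in \cite{Se99}. In \cite[Theorems 5.10 and 5.11]{Se00} he proved that it is caused by any chain of three Lagrangian spheres if $n$ is even, and of four if $n\geq 5$ is odd, provided that $M$ has contact type boundary, $[\omega]=0$ and $2c_1(M)=0$. He also treated closed four-manifolds with $2c_1(M)=0$. The case $n=3$, and that of closed manifolds of higher dimension, were left open. The assumption on $c_1$ is the basis of his method, which compares shifts in a $\Z$-grading of Floer cohomology.

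In this paper we replace the grading by the product. A positive word in Dehn twists, applied to a sphere $L$, produces a sequence of morphisms
\[
L=S_0\longrightarrow S_1\longrightarrow\cdots\longrightarrow S_p,
\]
the first of which has no left inverse. An auxiliary sphere, untouched by the twists, sees each of them as an isomorphism. If $S_p$ were isotopic to $L$, the composition would be an element of $HF(L,L)$ which is neither nilpotent nor invertible. In a ring of the form $\Lambda[t]/t^2$ there is no such element. The only holomorphic curve that has to be found is one arbitrarily small triangle, and for that reason the ambient manifold hardly matters. There are three applications.

{\bf (a) Knotted Lagrangian spheres.} Let $M$ be an arbitrary compact symplectic manifold of dimension $2n\geq4$, closed or with contact type boundary. We prove that $M$ contains infinitely many symplectically knotted Lagrangian spheres as soon as it contains an $(A_4)$-configuration ($n$ odd) or a $(D_4)$-configuration ($n$ even). Nothing is assumed about $[\omega]$ or $c_1$, and $n=3$ is included. For even $n$, an $(A_3)$-configuration is enough whenever the Floer cohomology ring of its middle sphere is not semisimple, and either one of Seidel's two cohomological assumptions guarantees that (Theorem \ref{th:main}). In the semisimple case the spheres in question become isomorphic in Floer theory, and in dimension four they can be actually isotopic.

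{\bf (b) Braid groups.} Take a chain $(L_0,\dots,L_m)$ of Lagrangian spheres in such an $M$, subject to the same proviso if $n$ is even. We show that the twists along $L_2,\dots,L_m$ generate a copy of the braid group $B_m$ in the symplectic mapping class group, and we determine which braids preserve the isotopy class of $L_1$ (Theorem \ref{th:braid}).

{\bf (c) Projective varieties.} Every smooth complete intersection of complex dimension at least two, other than a linear space or a quadric, contains infinitely many symplectically knotted Lagrangian spheres. Moreover, the map from its symplectic to its smooth mapping class group has infinite kernel. The same is true for smooth sections, of dimension $\geq 2$, of any projective manifold by hypersurfaces of degree $\geq3$ (Corollary \ref{th:projective}).

The closest earlier results, after \cite{Se00}, are the following. Khovanov and Seidel \cite{KS} computed the Floer cohomology of all the spheres obtained by braiding in the $(A_m)$ Milnor fibre, and proved faithfulness of the braid group action there. In that manifold they need no spare spheres, whereas in closed ones we do (see \ref{ex:sharp}). Keating's theorem on free subgroups \cite{Ke14} concerns exact manifolds, and the algebraic faithfulness theorems of \cite{ST,BT,NV} concern $\Z$-graded categories. For closed manifolds, a lot is known in dimension four, see for instance \cite{Se08a,Ev,LLW}. In higher dimensions Smith \cite{Sm} studied intersections of two quadrics, and Tonkonog \cite{To} showed that Dehn twists have infinite order in many divisors, using a holomorphic involution and a semipositivity condition. As far as I know, no criterion valid in all closed symplectic manifolds has been given before, either for knottedness or for faithfulness.

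Several ingredients are borrowed. The spheres themselves, and the use of an auxiliary sphere, come from \cite{Se99,Se00}. The morphisms $S_{i-1}\to S_i$ are suggested by the exact sequence of \cite{Se03}, although we do not use that sequence. Theorem \ref{th:basic} is a Floer-theoretic counterpart of the acyclicity of Dehornoy's ordering \cite{De}, and of the fact that positive twists of a surface move arcs to one side \cite{HKM}. The dichotomy for even-dimensional spheres is the one measured by the discriminant of Biran and Membrez \cite{BM}. For the foundations of Floer theory we rely on \cite{FOOO,Fu,AFOOO}; section \ref{subsec:floer} lists what is needed.

{\em Notation and conventions.} Throughout, $(M^{2n},\omega)$ is compact and connected, $n\geq2$, and $\partial M$ is empty or of (convex) contact type. Lagrangian spheres lie in the interior. Elements of $\Aut(M,\omega)$ and $\Diff(M)$ are the identity near $\partial M$. We write $L\simeq L'$ for Lagrangian isotopy of unoriented submanifolds. Since $H^1(S^n;\R)=0$, such an isotopy of spheres extends to a Hamiltonian isotopy of $M$.

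\section{Basic notions}

\subsection{Generalized Dehn twists}\label{subsec:twists}

Let $\Gamma$ be a tree. A $(\Gamma)$-configuration is a collection of Lagrangian spheres indexed by the vertices, in which two spheres meet transversally in one point if their vertices are joined by an edge, and are disjoint otherwise. Thus an $(A_m)$-configuration is a chain of $m$ spheres, and a $(D_4)$-configuration consists of a central sphere and three disjoint ones which meet it.

Let $\sigma$ be the circle action on $T^*S^n\setminus S^n$ given by the normalized geodesic flow, with period one. Fix $r>0$ and a smooth function $\psi:[0,\infty)\to[0,\frac12]$ which equals $\frac12$ near $0$, is positive on $[0,r)$, and vanishes on $[r,\infty)$. The model twist is $\xi\mapsto\sigma_{\psi(|\xi|)}(\xi)$, extended by the antipodal map on the zero-section. Given a Lagrangian sphere $V\subset M$ with a parametrization, one transplants the model (for small $r$) to a tubular neighbourhood of $V$, and obtains the generalized Dehn twist $\tau_V$. Its symplectic isotopy class does not depend on $\psi$ or on the neighbourhood \cite[section 5]{Se00}. Parametrizations will be arbitrary and omitted from the notation, and we write $\tau_i=\tau_{L_i}$.

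Twists along disjoint spheres commute. For an $(A_2)$-configuration $(L_1,L_2)$,
\begin{equation}\label{eq:braid}
\tau_1\tau_2(L_1)\simeq L_2,\qquad [\tau_1\tau_2\tau_1]=[\tau_2\tau_1\tau_2]\in\pi_0(\Aut(M,\omega)),
\end{equation}
by isotopies supported near $L_1\cup L_2$; see \cite[Appendix]{Se99} and \cite[Lemma 5.4]{Se00}.

\subsection{Floer cohomology}\label{subsec:floer}

Let $\Lambda$ be the Novikov field of series $\sum_j a_jT^{\lambda_j}$ with $a_j\in\C$ and real $\lambda_j\to\infty$. It is algebraically closed. Let $\Lambda_0$ and $\Lambda_+$ consist of the series with nonnegative and with positive exponents.

For a Lagrangian sphere $L$, write $1,x$ for the standard basis of $H^*(L)$. Then $H^*(L;\Lambda_0)$ is a unital, $\Z/2$-graded, filtered $A_\infty$-algebra with operations
\[
m_k=\sum_{\beta\in\pi_2(M,L)}T^{\omega(\beta)}m_{k,\beta},\qquad \deg m_{k,\beta}=2-k-\mu(\beta),\qquad k\geq0.
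\]
Here $\mu$ is the Maslov index. The class $\beta=0$ contributes the cup product, and all other contributions have $\omega(\beta)>0$. The spin structure on $L$ is unique. The orientation does not affect the $m_k$, since reversing it reverses the orientations of the moduli spaces as well.

A {\em brane} $\bL$ on $L$ consists of an orientation and an element $b\in H^{odd}(L;\Lambda_+)$ such that $\sum_k m_k(b,\dots,b)=w\cdot1$ for some scalar $w$, called the potential. Branes with a given potential are the objects of a $\Z/2$-graded $\Lambda$-linear category, with morphism spaces $HF(\bL,\bL')$. Up to equivalence it is independent of the almost complex structure and of other auxiliary choices. We will use the following standard properties.

\begin{itemize}
\item[(F1)] $HF(\bL,\bL)$ is the cohomology ring of $H^*(L;\Lambda)$, with the differential and product obtained by deforming $m_1$ and $m_2$ by $b$.

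\item[(F2)] If $L,L'$ are transverse, any branes on them determine an odd endomorphism $d$ of the $\Z/2$-graded vector space with basis $L\cap L'$. Its square is $\pm(w-w')$, and for $w=w'$ its cohomology is $HF(\bL,\bL')$.

\item[(F3)] For three pairwise transverse spheres without a common point, the coefficients of the product are virtual counts of stable $J$-holomorphic triangles, weighted by $T^{\mathrm{area}}$ and by insertions of the elements $b$. In particular, suppose that among the stable triangles with given corners there is only one of least area $a$, and that it is irreducible and regular. Then the coefficient lies in $T^a(\pm1+\Lambda_+)$, for any choice of branes.

\item[(F4)] The product $HF(\bL',\bL)\otimes HF(\bL,\bL')\to HF(\bL,\bL)$, followed by integration over $L$, is a perfect pairing.

\item[(F5)] An automorphism $\phi$ of $(M,\omega)$ induces a unital isomorphism $(f_k)_{k\geq0}$ between the filtered $A_\infty$-algebras of $L$ and $\phi(L)$, with $f_1\equiv(\phi^{-1})^*$ modulo $\Lambda_+$. It carries branes to branes, preserving potentials, Floer cohomology and products. If $\phi$ is Hamiltonian, $\phi(\bL)$ is isomorphic to $\bL$.

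\item[(F6)] If $M$ is closed, there is a unital ring homomorphism from the quantum cohomology $QH^*(M;\Lambda)$ to $HF(\bL,\bL)$. It is defined over $\Lambda_0$, and modulo $\Lambda_+$ it is given by restriction to $L$.
\end{itemize}

The algebras and bimodules are constructed in \cite{FOOO}. The category, including its cyclic structure and the map (F6), is constructed for finite transverse collections in \cite{AFOOO}; see Theorem 1.1 there. For (F5) see \cite[Theorems A and G]{FOOO} and \cite[sections 14--15]{Fu}. The last reference is phrased for $w=0$. For another fixed $w$ one subtracts $w\cdot 1$ from $m_0$ for all objects at once, which by unitality does not affect any of the relations. As usual, (F5) disposes of spheres which are not transverse. If $M$ has boundary, the maximum principle keeps all curves away from it. For exact or monotone $M$ no virtual techniques are required, see \cite{Se08b,Sh}.

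\subsection{Local spheres}

\begin{lemma}\label{th:exist}
On any Lagrangian sphere $L$, the element $b=0$ defines a brane.
\end{lemma}

\begin{proof}
The element $m_0$ has even degree, so for odd $n$ it is a multiple of $1$. For even $n$, write $m_0=w\cdot1+ux$. The twist $\tau_L$ maps $L$ to itself with degree $-1$ (this symmetry is used for a related purpose in \cite{BM}). Let $(f_k)$ be the induced automorphism. Since $f_0$ has odd degree, it vanishes, and the first of the equations for an $A_\infty$-homomorphism becomes $f_1(m_0)=m_0$. As $f_1(1)=1$, this says that $u(f_1(x)-x)=0$. But $f_1(x)-x\equiv-2x$ modulo $\Lambda_+$, hence $u=0$.
\end{proof}

Call two Lagrangian spheres {\em adjacent} if, after Lagrangian isotopies, they form an $(A_2)$-configuration.

\begin{lemma}\label{th:adjacent}
Any two branes $\bK,\bL$ on adjacent spheres have the same potential, and $HF(\bK,\bL)$ is one-dimensional.
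\end{lemma}

\begin{proof}
By (F5) we may suppose that the spheres meet transversally in one point. An odd endomorphism of a one-dimensional graded space is zero. Now apply (F2).
\end{proof}

We say that $L$ is {\em local} if $HF(\bL,\bL)\cong\Lambda[t]/t^2$, as an ungraded algebra, for every brane on $L$. This property is preserved by symplectic automorphisms, and hence by Lagrangian isotopies. In view of \eqref{eq:braid}, if one sphere in a configuration is local then all of them are.

\begin{lemma}\label{th:odd}
If $n$ is odd, any Lagrangian sphere which is adjacent to another one is local.
\end{lemma}

\begin{proof}
Let $K,L$ be adjacent, and choose branes. The algebra $HF(\bL,\bL)$ acts unitally on the line $HF(\bK,\bL)$, so it is not zero. Being the cohomology of a two-dimensional complex, it must have the basis $1,x$. For parity reasons $x$ acts on the line by zero, and $x^2=c\cdot1$ for some scalar $c$. Letting $x^2$ act shows that $c=0$.
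\end{proof}

For even $n$ one necessarily has $b=0$ and $m_1=0$. Then $HF(\bL,\bL)$ is a two-dimensional unital algebra, so it is either $\Lambda[t]/t^2$ or $\Lambda\times\Lambda$.

\begin{lemma}\label{th:even}
Let $n$ be even. Each of the following conditions implies that the Lagrangian sphere $L$ is local:
\begin{itemize}
\item[(i)] $L$ is the central sphere of a $(D_4)$-configuration;
\item[(ii)] there is no $A\in\pi_2(M)$ with $\omega(A)>0$ and $c_1(A)=n$;
\item[(iii)] $M$ is closed, and the Poincar\'e dual of $[L]$ is nilpotent in $QH^*(M;\Lambda)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $K_1,K_2,K_3$ be the other spheres, and choose branes; all have the same potential. By (F4) there are nonzero elements $z_i\in HF(\bL,\bL)$ which factor through $\bK_i$. For $i\neq j$ one has $HF(\bK_j,\bK_i)=0$, and therefore $z_iz_j=0$. The ring $\Lambda\times\Lambda$ does not contain three such elements.

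(ii) The class $m_{2,\beta}(x,x)$ has degree $2n-\mu(\beta)$. If it is nonzero, then $\mu(\beta)\in\{n,2n\}$ and $\omega(\beta)>0$. Because $L$ is simply connected, $\beta$ comes from some $A\in\pi_2(M)$, with $2c_1(A)=\mu(\beta)$. Then $A$ or $2A$ violates the assumption. Hence $x^2=0$.

(iii) The Poincar\'e dual of $[L]$ restricts to $\pm2x$ on $L$. Its image under (F6) is therefore a nonzero nilpotent element.
\end{proof}

\section{Positive words in Dehn twists}

\subsection{A small triangle}

We call an ordered triple $(K,L,L')$ of pairwise adjacent spheres {\em composable} if the product of one-dimensional spaces
\[
HF(\bL,\bL')\otimes HF(\bK,\bL)\longrightarrow HF(\bK,\bL')
\]
is nonzero for all choices of branes. By (F5), composability is preserved if one applies an automorphism to the whole triple, or a Lagrangian isotopy to any one of its members.

\begin{lemma}\label{th:position}
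Let $(K,L,V)$ be an $(A_3)$-configuration, $\{z\}=K\cap L$, and $\epsilon=\pm1$. There is a sphere $L'\simeq\tau_V^\epsilon(L)$ with $L'\cap K=L'\cap L=\{z\}$, and a Darboux chart centred at $z$ in which
\[
K=i\R^n,\qquad L=\R^n,\qquad L'=(1+i\kappa\eta)\R^n.
\]
Here $\eta>0$, and $\kappa$ is $\epsilon$ times a universal sign.
\end{lemma}

\begin{proof}
Define $\tau_V$ using a tubular neighbourhood $\{|\xi|\leq2r\}$ of $V$ which avoids $K$, and which meets $L$ exactly in the cotangent fibre over the point $y$ of $L\cap V$. Let $q$ be geodesic normal coordinates on $V$ at $y$, and $p$ the dual coordinates. Then $p$ is a coordinate system on that fibre. If $|p|<r$, the twist moves $(0,p)$ into the fibre over a point at distance $2\pi\psi(|p|)\in(0,\pi]$ from $y$. Hence
\[
L\cap\tau_V^\epsilon(L)=D:=L\setminus\{|p|<r\}.
\]
This is a closed ball with $z$ in its interior. Moreover, for $|p|$ close to $r$,
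\begin{equation}\label{eq:fibre}
\tau_V^\epsilon(0,p)=\big(\pm2\pi\epsilon\,\psi(|p|)\,p/|p|,\;p\big),
\end{equation}
with a sign that depends only on conventions.

Identify a neighbourhood of $L$ with one of the zero-section in $T^*L$, in such a way that $K$ becomes the fibre over $z$, and that the projection is $(q,p)\mapsto p$ over a neighbourhood of $\{|p|\leq r\}$. Choose $r'<r$ close to $r$, and put $D'=L\setminus\{|p|<r'\}$. Define $k:D'\to\R$ by $k=0$ on $D$, and $k=2\pi\int_{|p|}^r\psi(s)\,ds$ on the annulus $r'\leq|p|\leq r$. By \eqref{eq:fibre}, $\tau_V^\epsilon(L)$ is the union of the graph of $\kappa\,dk$ and a compact piece which is disjoint from $K\cup L$, where $\kappa=\pm\epsilon$.

Take a function $f$ on the ball $D'$ which equals $-|p|$ on the annulus, and whose only critical point is a nondegenerate minimum at $z$. Then $dk$ is everywhere a nonnegative multiple of $df$. Fix $r''\in(r',r)$, and a cutoff function $\chi$ on $D'$ which vanishes near $\partial D'$ and equals $1$ outside $\{|p|<r''\}$. Set
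\[
h=\kappa(k+\eta\chi f).
\]
Where $\chi=1$, the only critical point of $h$ is $z$. On $\{r'\leq|p|\leq r''\}$ the form $dk$ has no zeros, so neither has $dh$ if $\eta>0$ is small. Let $L'$ be the result of replacing the graph of $\kappa\,dk$ by that of $dh$. For small $\eta$ this is an embedded sphere, Lagrangian isotopic to $\tau_V^\epsilon(L)$, and it meets $K$ and $L$ only at $z$. Finally, choose coordinates $u$ on $L$ near $z$ in which $f=f(z)+\frac12|u|^2$. The induced chart on $T^*L$ is the required one.
\end{proof}

\begin{lemma}\label{th:triangle}
There is a universal sign $\epsilon$ such that $(K,L,\tau_V^\epsilon(L))$ is composable for every $(A_3)$-configuration $(K,L,V)$.
\end{lemma}

The value of $\epsilon$ depends on conventions and will play no role.

\begin{proof}
Take $L'$ and the chart from Lemma \ref{th:position}. Let $B$ be a small closed ball around $z$ in the chart, and $J$ a compatible almost complex structure which is standard near $B$. Choose a Hamiltonian vector field which equals $(1,\dots,1)\in\C^n$ near $B$, and let $K_\delta$ be the image of $K$ under its flow for a small time $\delta>0$. Any two of $K_\delta,L,L'$ meet transversally in a single point, which is close to $z$. Inside $B$, the three spheres are the $n$-th Cartesian powers of the real lines
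\[
\delta+i\R,\qquad \R,\qquad (1+i\kappa\eta)\R
\]
in $\C$. These lines bound a triangle $\Delta$ of area $\eta\delta^2/2$. Changing the sign of $\kappa$ reflects $\Delta$ in the real axis, which reverses the cyclic order of its sides. We choose $\epsilon$ so that this order is the one which occurs in the definition of the product.

Outside the concentric ball of half the radius, the three spheres are a positive distance apart, uniformly for small $\delta$. The monotonicity lemma therefore gives $\hbar>0$, independent of $\delta$, with the following property: a nonconstant $J$-holomorphic sphere, or polygon with boundary on $K_\delta\cup L\cup L'$, has area at least $\hbar$ unless it lies in $B$. Take $\delta$ so small that $\Delta^n\subset B$ and $a=n\eta\delta^2/2<\hbar$.

Consider a stable triangle of area less than $\hbar$ with the boundary conditions of the product. It lies in $B$. One of its components has three corners. Each of the others is closed, or has boundary on at most two of our three affine subspaces. The radial primitive of $\omega$ centred at the intersection point of two such subspaces vanishes on both, so these other components have zero area. By stability they are absent.

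Each coordinate of the remaining map is a bounded holomorphic function on the disc, which takes the three boundary arcs to the three lines, and the corners to the vertices of $\Delta$. Its boundary has winding number one around interior points of $\Delta$, and zero around all other points off the lines. By the argument principle, it is the Riemann map onto $\Delta$ with the prescribed corners. Thus there is exactly one stable triangle of area less than $\hbar$, and its area is $a$. Its linearized operator is the sum of $n$ copies of the operator belonging to an embedded plane triangle with convex corners, which is invertible \cite[section 13]{Se08b}. By (F3) the product has a nonzero coefficient, whichever branes are used.
\end{proof}

\subsection{The basic result}

\begin{theorem}\label{th:basic}
Let $(K,L)$ be an $(A_2)$-configuration in which $L$ is local. Let $\phi=\phi_1\cdots\phi_s$ be a product of symplectic automorphisms, each of one of the following types:
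\begin{itemize}
\item[(I)] $\phi_j(K)\simeq K$ and $\phi_j(L)\simeq L$;
\item[(II)] $\phi_j=\tau_{V_j}$, where $(K,L,V_j)$ is an $(A_3)$-configuration.
\end{itemize}
If there is at least one factor of type {\rm(II)}, then $\phi(L)\not\simeq L$.
\end{theorem}

\begin{proof}
The conclusions for $\phi$ and for $\phi^{-1}$ are equivalent. We may therefore assume that the factors of type (II) are $\tau_{V_j}^\epsilon$, with $\epsilon$ as in Lemma \ref{th:triangle}.

Put $\Phi_j=\phi_1\cdots\phi_j$, with $\Phi_0$ the identity. Then $\Phi_j(K)\simeq K$ for all $j$. If $\phi_j$ has type (I), then $\Phi_j(L)\simeq\Phi_{j-1}(L)$. If it has type (II), we apply $\Phi_{j-1}$ to the composable triple $(K,L,\phi_j(L))$, and find that $(K,\Phi_{j-1}(L),\Phi_j(L))$ is composable. Omitting the steps of type (I) leaves a sequence of spheres
\[
S_0=L,\quad S_1,\quad\dots,\quad S_p\simeq\phi(L),\qquad p\geq1,
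\]
such that every triple $(K,S_{i-1},S_i)$ is composable.

Suppose that $\phi(L)\simeq L$. Since only isotopy classes matter, we can take $S_p=L$. Choose branes $\bK$ and $\bS_i$, with $\bS_0=\bS_p=\bL$. By Lemma \ref{th:adjacent} they all have the same potential. Let $a_i$ be a generator of $HF(\bS_{i-1},\bS_i)$. Composition with $a_i$ is an isomorphism $HF(\bK,\bS_{i-1})\to HF(\bK,\bS_i)$. Hence
\[
e=a_p\cdots a_1\in HF(\bL,\bL)
\]
acts invertibly on the line $HF(\bK,\bL)$, and cannot be nilpotent. Since $L$ is local, $e$ is invertible. It follows that $a_1$ has a left inverse, so that composition with $a_1$ is an injection
\[
HF(\bL,\bL)\longrightarrow HF(\bL,\bS_1).
\]
This is absurd, because the first space has dimension two and the second has dimension one.
\end{proof}

\section{Knotted Lagrangian spheres}

\subsection{The topological point of view}

For even $n$ the necessary facts are known. If $(L_1,L_2)$ is an $(A_2)$-configuration, the spheres $\tau_2^{2k}(L_1)$ are smoothly isotopic to $L_1$ \cite[Lemma 5.3]{Se00}. Moreover, $\tau_2$ has finite order in $\pi_0(\Diff(M))$; see \cite[Lemma 6.3]{Se99} for $n=2$, and \cite{KK,KR} in general.

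For odd $n$ we use the following theorem of Kauffman and Krylov \cite{KK}, which extends work of Kreck \cite{Kr}. Let $W^{2n}$, $n\geq3$, be a parallelizable manifold obtained by attaching $n$-handles to a ball. Let $\mathcal V\subset\pi_0(\Diff(W,\partial W))$ consist of the classes whose variation $H_n(W,\partial W)\to H_n(W)$ is zero. Then there is an exact sequence
\begin{equation}\label{eq:kreck}
\Theta_{2n+1}\longrightarrow\mathcal V\stackrel{\nu}{\longrightarrow}\Hom\big(H_n(W,\partial W),\,S\pi_n(SO(n))\big).
\end{equation}
Here $\Theta_{2n+1}$ is the finite group of homotopy spheres, and its image consists of the diffeomorphisms supported in a ball. The group $S\pi_n(SO(n))$ is the image of $\pi_n(SO(n))$ in $\pi_n(SO(n+1))$. The map $\nu$ records the action on normal bundles of middle-dimensional cycles, and is equivariant for conjugation. The original statement concerns pseudo-isotopy, which by Cerf's theorem makes no difference. For $n=3$ our $W$ will be $S^3\times S^3$ minus a ball, a case which is also explained in \cite[section 1]{Kra}.

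\begin{lemma}\label{th:smooth}
Let $n\geq3$ be odd, and let $(L_2,L_3)$ be an $(A_2)$-configuration. Then $\phi=(\tau_2\tau_3)^6$ is smoothly isotopic to a diffeomorphism supported in a ball. In particular it has finite order in $\pi_0(\Diff(M))$, and it preserves the smooth isotopy class of every Lagrangian sphere.
\end{lemma}

\begin{proof}
Let $W$ be a regular neighbourhood of $L_2\cup L_3$ which contains the supports of the twists. It is a plumbing of two cotangent disc bundles, so \eqref{eq:kreck} applies. Its intersection form is unimodular, and hence $H_n(W,\partial W)\cong H_n(W)$ has the basis $[L_2],[L_3]$. By the Picard--Lefschetz formula, $(\tau_2\tau_3)^3$ acts on this group as $-1$. Therefore $[\phi]\in\mathcal V$.

The braid relation implies that $[\phi]$ commutes with $[\tau_2]$ and $[\tau_3]$, so the homomorphism $\nu(\phi)$ is invariant under both. Since $(\tau_2)_*[L_3]=[L_3]\pm[L_2]$, it vanishes on $[L_2]$. By symmetry it vanishes on $[L_3]$. Hence $[\phi]$ comes from $\Theta_{2n+1}$. For the last assertion, move the ball off the given sphere.
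\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{th:main}
Let $(M^{2n},\omega)$, $n\geq2$, be a compact symplectic manifold, closed or with contact type boundary. Consider one of the following situations.
\begin{itemize}
\item[(a)] $n$ is odd, $(L_0,L_1,L_2,L_3)$ is any $(A_4)$-configuration, and $\phi=(\tau_2\tau_3)^6$.
\item[(b)] $n$ is even, $(L_0,L_1,L_2)$ is an $(A_3)$-configuration with $L_1$ local, and $\phi=\tau_2^2$.
\end{itemize}
Then the spheres $\phi^k(L_1)$, $k\in\Z$, lie in a single smooth isotopy class and in pairwise different Lagrangian isotopy classes. Moreover, the kernel of $\pi_0(\Aut(M,\omega))\to\pi_0(\Diff(M))$ contains an element of infinite order.

The locality assumption in {\rm(b)} holds if the configuration is part of a $(D_4)$-configuration, and also under conditions {\rm(ii)} or {\rm(iii)} of Lemma \ref{th:even}.
\end{theorem}

\begin{proof}
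In case (a), $L_1$ is local by Lemma \ref{th:odd}. In both cases we apply Theorem \ref{th:basic} with $(K,L)=(L_0,L_1)$. The twist $\tau_2$ has type (II). The twist $\tau_3$ can be supported away from $L_0\cup L_1$, so it has type (I). Hence $\phi^k(L_1)\not\simeq L_1$ for all $k>0$. Applying powers of $\phi$, we get $\phi^k(L_1)\not\simeq\phi^l(L_1)$ whenever $k\neq l$. In particular $[\phi]$ has infinite order in $\pi_0(\Aut(M,\omega))$. By the previous subsection, all these spheres are smoothly isotopic, and a positive power of $\phi$ is smoothly isotopic to the identity. The last sentence follows from Lemma \ref{th:even}.
\end{proof}

Condition (ii) holds if $[\omega]=0$, and also if $c_1$ is torsion. Thus Theorems 5.10, 5.11 and 5.17 of \cite{Se00} are special cases. The next result shows that, for Floer cohomology with our coefficients, locality is exactly the right assumption in (b).

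\begin{prop}\label{th:converse}
Let $n$ be even, and let $(L_0,L_1,L_2)$ be an $(A_3)$-configuration in which $L_1$ is not local. Then the branes on the spheres $\tau_2^{2k}(L_1)$ are all isomorphic, if one disregards the $\Z/2$-grading.
\end{prop}

\begin{proof}
We identify spheres with their branes, and work in the additive and idempotent completion of the ungraded category. Put $S_j=\tau_2^{\epsilon j}(L_1)$, with $\epsilon$ as in Lemma \ref{th:triangle}. Each $S_j$ is adjacent to $L_2$, and $(L_0,S_j,S_{j+1})$ is composable. None of these spheres is local, so each is the sum of two objects which have endomorphism ring $\Lambda$ and no nonzero morphisms between them.

If two of the spheres are adjacent, the generators of their Floer groups in the two directions have nonzero composition, by (F4). It follows that they have exactly one summand in common, up to isomorphism, and that the generators are given by projection to that summand followed by inclusion.

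Write $L_1=P\oplus Q$, where $P$ is shared with $L_0$. Since $HF(L_0,L_2)=0$, the object $P$ is not a summand of $L_2$, and so $L_2\cong Q\oplus R$ for some $R$. Composability says that the summand which $S_j$ shares with $S_{j+1}$ is the one it shares with $L_0$. Hence $P$ is a summand of $S_1$ and of $S_2$. The other summand of $S_j$ is $Q$ or $R$, and it changes at each step. Therefore $S_2\cong P\oplus Q=L_1$. Now apply powers of $\tau_2^2$.
\end{proof}

\subsection{Braid groups}

Let $(L_0,\dots,L_m)$, $m\geq2$, be an $(A_{m+1})$-configuration. We number the standard generators of the braid group $B_m$ as $s_2,\dots,s_m$. By \eqref{eq:braid}, the assignment $s_i\mapsto[\tau_i]$ defines a homomorphism
\[
\rho:B_m\longrightarrow\pi_0(\Aut(M,\omega)).
\]

\begin{theorem}\label{th:braid}
Suppose that $n$ is odd, or that $n$ is even and $L_1$ is local. Then a braid preserves the Lagrangian isotopy class of $L_1$ if and only if it lies in the subgroup generated by $s_3,\dots,s_m$. Moreover, $\rho$ is injective.
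\end{theorem}

\begin{proof}
Under either assumption all the $L_i$ are local. The twists $\tau_3,\dots,\tau_m$ and their inverses fix $L_0$ and $L_1$, which proves one direction. For the other we use Dehornoy's comparison theorem \cite{De,DDRW}: if $\beta\notin\langle s_3,\dots,s_m\rangle$, then $\beta$ or $\beta^{-1}$ is represented by a word which contains $s_2$ but not $s_2^{-1}$. Theorem \ref{th:basic}, with $(K,L)=(L_0,L_1)$, applies to such a word. Hence $\rho(\beta)(L_1)\not\simeq L_1$.

Now let $\beta\neq1$, and take the largest $i$ for which $\beta\in\langle s_i,\dots,s_m\rangle$. The first part, applied to the shorter chain $(L_{i-2},\dots,L_m)$, shows that $\rho(\beta)(L_{i-1})\not\simeq L_{i-1}$. So $\rho(\beta)\neq1$.
\end{proof}

\subsection{Projective varieties}

\begin{cor}\label{th:projective}
Let $Y\subset\CP{N}$ be a connected projective manifold. Let $X$ be a transverse intersection of $Y$ with a hypersurface of degree $d\geq3$, or with two quadrics. Assume that $n=\dim_\C X\geq2$, and equip $X$ with the Fubini--Study form. Then $X$ contains infinitely many symplectically knotted Lagrangian spheres, and $\pi_0(\Aut(X,\omega))\to\pi_0(\Diff(X))$ has infinite kernel. In particular this holds for every smooth complete intersection of dimension $\geq2$ which is not a linear space or a quadric.
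\end{cor}

\begin{proof}
The diagram $(D_5)$ contains both $(A_4)$ and $(D_4)$, so by Theorem \ref{th:main} it is enough to find a $(D_5)$-configuration. By Moser's theorem, all transverse intersections of the given degrees are symplectically isomorphic. We are therefore free to choose the equations.

Pick a point of $Y$ in an affine chart, and affine-linear functions which restrict to local coordinates on $Y$ centred at that point. Call them $x,y,z,u_1,\dots,u_{n-2}$, with one more coordinate $v$ in the case of two quadrics. In the first case consider the equation
\[
x^2y+y^2z+z^2+\textstyle\sum_ju_j^2=0,
\]
homogenized to degree $d$. In the second case consider the pair
\[
v=x^2+yz,\qquad yv+z^2+\textstyle\sum_ju_j^2=0,
\]
which defines the same germ. The substitution $z'=z+y^2/2$ turns its equation into $x^2y-y^4/4+z'^2+\sum_ju_j^2=0$. This is the singularity of type $(D_5)$.

By Bertini's theorem, a generic small perturbation of the equations defines a transverse intersection $X$. The part of $X$ in a small ball around our point is a Milnor fibre of the singularity. The Fubini--Study potential is a function of the radius, and makes this part into a Liouville domain. The completion of a Milnor fibre is independent of the choice of coordinates and of K\"ahler potential (compare \cite[section 2]{Ke15}). For a simple singularity it is the completed plumbing of copies of $T^*S^n$ along the Dynkin diagram, whose zero-sections form a configuration of that type. The backward Liouville flow moves this configuration into the domain, hence into $X$.
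\end{proof}

\begin{comments}\label{ex:sharp}
(a) Let $n$ be even. Condition (ii) of Lemma \ref{th:even} holds if $c_1$ is a nonpositive multiple of $[\omega]$, or if the minimal Chern number does not divide $n$. Condition (iii) holds on any projective manifold with nef canonical bundle, for any K\"ahler form. Indeed, rational curves then have $c_1\leq0$, so every term in a quantum product has degree at least the sum of the degrees of the factors. In all these manifolds, every $(A_3)$-configuration gives rise to infinitely many knotted spheres.

(b) For even $n$ some assumption is necessary. The monotone del Pezzo surface of degree five contains an $(A_4)$-configuration, but Evans \cite{Ev} proved that homologous Lagrangian spheres in it are Lagrangian isotopic. If $n\geq4$ is even and $L_1$ is not local, our method does not decide whether $\tau_2^2(L_1)\simeq L_1$; Proposition \ref{th:converse} explains why.

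(c) In Theorem \ref{th:braid} one cannot add $\tau_1$ to the list of generators. The monotone del Pezzo surface of degree four contains a chain $(L_0,\dots,L_3)$ of local spheres whose twists come from the mapping class group of the two-sphere with five marked points \cite[section 1]{Se08a}. In that group the full twist around four of the points is trivial. Hence $\tau_1\tau_2\tau_3$ has finite order, and the homomorphism from $B_4$ defined by $\tau_1,\tau_2,\tau_3$ is not injective.
\end{comments}

\end{document}
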